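# Relaxation of a directed polymer in a random medium: proof of ψ = θ for the barrier exponent in every dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the Langevin dynamics of an elastic line of length $L$ in a Gaussian random potential of finite range, in any transverse dimension and at any positive temperature. The barrier $B(L)$ is the logarithm of the relaxation time, and $\Sigma(L)$ is the size of the free-energy fluctuations up to length $L$. We prove that (i) $B(L)=\Sigma(L)L^{o(1)}$, without any scaling assumption, and (ii) if $\Sigma(L)$ is of order $L^\theta$ with $\theta>0$, then $B(L)$ is of order $L^\theta$, with no logarithmic correction. The barrier exponent is therefore $\psi=\theta$. Monthus and Garel conjectured that $\psi=1/2$ in all dimensions when the chaos exponent $1/2-\theta$ is positive. For this model, that conclusion fails whenever its hypothesis holds.

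## I. Introduction

### A. Barrier exponent and free-energy exponent

The free energy of a directed polymer of length $L$ in a random medium fluctuates by an amount $L^\theta$. Its dynamics is activated, with a relaxation time of order $\exp(L^\psi)$. Huse and Henley [1] assumed that $\psi=\theta$, and this identity underlies the usual theory of flux-line creep.

Monthus and Garel [2] questioned it. In the droplet theory [3], the energy and the entropy each fluctuate as $L^{d_s/2}$, with $d_s=1$ for a line, and only their difference is of order $L^\theta$. They argued that local moves cannot maintain this cancellation. They therefore conjectured $\psi=d_s/2$ for systems with a positive chaos exponent $\zeta=d_s/2-\theta$.

### B. Debate on the value of ψ

The closest earlier work is that of Mikheev, Drossel and Kardar [4] in one transverse dimension, and of Drossel [5] in two. They placed the zero-temperature energy barrier between $L^\theta$ and $L^\theta$ times a logarithmic factor. These arguments rely on simulations and on assumed scaling forms and tails, and they leave out the entropy on which the objection of [2] rests. Dynamical simulations have supported both $\psi\simeq1/2$ [6,7] and $\psi=1/3$ [8].

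On the rigorous side, Bakhtin and Chen [9] studied the invariant measures of the Langevin dynamics in dimension $1+1$. Relaxation bounds are known for polymers without disorder [10], and for disordered bridges that are Brownian at large scales [11]. We know of no published proof of $\psi=\theta$ in the disorder-dominated phase. Beyond one transverse dimension there is no exact solution and no ordering of paths. The line can also go around obstacles, so even $\psi\ge\theta$ needs an argument [5].

### C. Model and main result

The monomers are $x_1,\dots,x_{L-1}\in\mathbb R^d$, with $x_0=x_L=0$. The energy is

$$H(x)=\frac12\sum_{t=1}^{L}|x_t-x_{t-1}|^2-\sum_{t=1}^{L-1}V_t(x_t).\tag{1}$$

The $V_t$ are independent copies of a centered stationary Gaussian field. Its covariance is smooth and vanishes at distances $\ge\rho$. Any line tension and any positive temperature reduce to Eq. (1) by rescaling. We write $\mathbb P$ and $\mathbb E$ for the disorder.

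The dynamics $\dot x=-\nabla H+\sqrt2\,\xi$, with $\xi$ a white noise, is reversible for the Gibbs measure $\mu\propto e^{-H}$. Its relaxation time $\tau_L$ is the inverse spectral gap, that is, the best constant in

$$\mathrm{Var}_\mu f\le\tau_L\,\mathcal E(f),\qquad \mathcal E(f)=\mu(|\nabla f|^2),\tag{2}$$

for bounded Lipschitz $f$. Let $\sigma_L$ be the standard deviation of $\ln\int e^{-H}dx$, with $\sigma_1=0$. Set

$$B(L)=\ln(e+\tau_L),\qquad \Sigma(L)=1+\max_{\ell\le L}\sigma_\ell .\tag{3}$$

**Theorem.** *Let $d\ge1$.*

*(i) For every $\epsilon>0$, with probability tending to one,*

$$L^{-\epsilon}\,\Sigma(L)\le B(L)\le L^{\epsilon}\,\Sigma(L).$$

*(ii) Suppose that $\Sigma(\ell)\le C(\ell/L)^{a_0}\Sigma(L)$ for some $C,a_0>0$ and all $\ell\le L$. Then for every $\eta>0$ there is $C_\eta$ such that, for all large $L$, with probability at least $1-\eta$,*

$$\Sigma(L)/C_\eta\le B(L)\le C_\eta\,\Sigma(L).$$

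By (i), if either exponent $\psi$ or $\theta$ exists, then both exist and are equal. The hypothesis of (ii) holds whenever $\sigma_L$ is of order $L^\theta$ with $\theta>0$.

### D. Organization of the paper

Section II shows that the standard deviation controls the free energies of all segments at once. Sections III and IV prove the upper and lower bounds. Section V returns to the conjecture and to the numerical data, and Section VI concludes.

## II. Free energy of a segment

Fix $a\in(0,1/5]$ and define

$$\phi(L)=\max_{\ell\le L}\,(L/\ell)^a(1+\sigma_\ell).$$

For $\ell\le L$ we have

$$\phi(L)\ge L^a,\qquad \phi(\ell)\le(\ell/L)^a\phi(L),\qquad \Sigma(L)\le\phi(L)\le L^a\Sigma(L).\tag{4}$$

Constants $C,c>0$ may depend on $d$, $a$ and the covariance, and may change from line to line.

### A. Reminder on the statics

Let $s<t$ be integers and $w=(x,y)\in\mathbb R^{2d}$. Let $\bar z_u$ be the linear interpolation from $x$ at $s$ to $y$ at $t$. Put $z_u=\bar z_u+b_u$, where $b$ is a Brownian bridge on $[s,t]$ with average $E_b$. Define

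$$F_{s,t}(w)=\ln E_b\exp\sum_{s<u<t}V_u(z_u),\qquad m_\ell=\mathbb EF_{0,\ell}(0),\qquad X_{s,t}=F_{s,t}-m_{t-s}.$$

A shift of $w$ only translates each $V_u$. Hence $X_{s,t}$ is a centered stationary field on $\mathbb R^{2d}$, with variance $\sigma_{t-s}^2$. This is the statistical tilt symmetry [12].

Cutting the segment at $s=t_0<\dots<t_k=t$ gives

$$X_{s,t}(w)+\delta=\ln E_b\exp\Big[\sum_{j=1}^kX_{t_{j-1},t_j}(z_{t_{j-1}},z_{t_j})+\sum_{j=1}^{k-1}V_{t_j}(z_{t_j})\Big],\tag{5}$$

where $\delta=m_{t-s}-\sum_jm_{t_j-t_{j-1}}$. For two pieces of lengths $n,n'$ we write $\delta(n,n')$. Jensen's inequality gives $\delta\ge0$ and $0\le m_\ell\le C\ell$.

For a path, write $\|b\|=\max_u|b_u|$. Then $|z_u|^2\le2|w|^2+2\|b\|^2$. Choose $c_0\in(0,1]$ such that $E_be^{c_0\|b\|^2/\ell}\le e$ for bridges of every length $\ell$. By Jensen's inequality,

$$\big|\ln E_be^{\pm\kappa\|b\|^2}\big|\le\kappa\ell/c_0\qquad(0\le\kappa\le c_0/\ell).\tag{6}$$

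For a stationary field $W$ on $\mathbb R^n$, define the bracket

$$[W]_\kappa=\sup_w\big(|W(w)|-\kappa|w|^2\big)\ge0 .$$

The effect of weakening the penalty is bounded by

$$\mathbb Ee^{[W]_{\eta\kappa}/\lambda}\le\eta^{-n/2}\,\mathbb Ee^{[W]_\kappa/\lambda}\qquad(0<\eta<1,\ \lambda>0).\tag{7}$$

To see this, let $S(v)=\sup_w(|W(w)|-\kappa|w-v|^2)$, which has the law of $[W]_\kappa$. Let $\kappa'=\eta\kappa/(1-\eta)$. A Gaussian integration gives, for every $w$,

$$\Big(\frac{\pi\lambda}{\kappa+\kappa'}\Big)^{n/2}e^{(|W(w)|-\eta\kappa|w|^2)/\lambda}\le\int e^{(S(v)-\kappa'|v|^2)/\lambda}\,dv .$$

Taking the supremum over $w$ and averaging yields Eq. (7).

The suprema of $|V_t|$ and $|\nabla V_t|$ on a unit cube have Gaussian tails, by the Borell–TIS inequality [13]. Summing over cubes and using Eq. (7), we get

$$\mathbb Ee^{[V_t]_\kappa}\le C\kappa^{-d/2}\qquad(\kappa\le1).\tag{8}$$

### B. Concentration at the scale of the standard deviation

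The next lemma is a polymer analogue of results for rotationally invariant first-passage percolation by Basu, Sidoravicius and Sly [14] and by Armstrong and Bou-Rabee [15]. The induction on scales, and the record lengths of Section IV, are in the spirit of [14].

**Lemma 1.** *There is $K$ such that $\mathbb E\exp\big([X_{0,L}]_{1/L}/(K\phi(L))\big)\le4$ for all $L$.*

*Proof.* We use induction on $L$, starting from $X_{0,1}=0$. Write

$$X=X_{0,L},\quad S=[X]_{1/L},\quad\lambda=K\phi(L),\quad\kappa=c_0/(7L),\quad\alpha=(2/3)^a .$$

No constant in this proof depends on $K\ge2$.

*Step 1: a weaker bound.* Cut at $\lfloor L/2\rfloor$. Let $A$ be the sum of the brackets $[\cdot]_\kappa$ of the three independent fields in Eq. (5). The exponent there is at most $A+7\kappa|w|^2+6\kappa\|b\|^2$ in absolute value. Hence $|X(w)+\delta|\le A+|w|^2/L+1$. Averaging at $w=0$ gives

$$\delta\le\mathbb EA+1,\qquad S\le A+\mathbb EA+2.\tag{9}$$

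Both pieces have lengths in $[L/3,2L/3]$. The induction hypothesis and Eqs. (4), (7), (8) give

$$\mathbb Ee^{S/(\alpha\lambda)}\le C_1.\tag{10}$$

Define $p$ by $C_1^\alpha p^{1-\alpha}=1$. It suffices to prove $\mathbb P(S>\lambda)\le p$, since Hölder's inequality then gives $\mathbb Ee^{S/\lambda}\le e+1$.

Iterating Eq. (9) also shows that $\mathbb Ee^S<\infty$ for each $L$. Any bounded range of $L$ is therefore covered by taking $K$ large.

*Step 2: distant endpoints.* Let $\mathcal B=\{|w|^2\le ML\lambda\}$, with $M\ge1$. If $|X(w)|>|w|^2/L$ somewhere outside $\mathcal B$, then $[X]_{1/(2L)}>M\lambda/2$. By Eqs. (7) and (10), this has probability at most $Ce^{-M/2}$.

*Step 3: continuity in $\mathcal B$.* Take $\epsilon\le1/6$ and $L\ge1/\epsilon$. Cut at $\ell=\lceil\epsilon L\rceil$ and at $L-\ell$, and let $X'$ be the field of the middle piece. Put

$$Y(w)=\ln E_be^{X'(z_\ell,z_{L-\ell})},$$

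and let $\nu_w$ be the law of $b$ reweighted by this exponential.

Outside an event of probability $Ce^{-M}$ we have $[X']_\kappa\le M\lambda$. Then Eq. (6) gives, on $\mathcal B$,

$$\ln\nu_w\big(e^{\kappa\|b\|^2}\big)\le2[X']_\kappa+8\kappa|w|^2+2\le CM\lambda .\tag{11}$$

The inverse covariance of $(z_\ell,z_{L-\ell})$ has norm at most $3/\ell$. Differentiating their Gaussian density, we obtain

$$|\nabla Y|\le C\nu_w(\|b\|)/\ell\le C\epsilon^{-1}\sqrt{M\lambda/L}\quad\text{on }\mathcal B.\tag{12}$$

Let $A'$ be the sum of the brackets $[\cdot]_{\epsilon\kappa/9}$ of the four other fields in Eq. (5). These fields contribute at most $A'+\epsilon\kappa(|w|^2+\|b\|^2)$ in absolute value. By Eq. (11) and Jensen's inequality,

$$|X+\delta-Y|\le A'+C\epsilon M\lambda\quad\text{on }\mathcal B.\tag{13}$$

The induction hypothesis and Eqs. (4), (7), (8) give $\mathbb EA'\le C\lambda\epsilon^a\ln(1/\epsilon)$.

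*Step 4: choice of constants.* Choose $M$ so that the two exceptional events have total probability at most $p/3$. Choose $\epsilon$ so that the right side of Eq. (13) exceeds $\lambda/8$ with probability at most $p/3$.

Outside these events, Eqs. (12) and (13) show that every value of $X$ on $\mathcal B$ is within $\lambda/2$ of its value at one of $N$ deterministic points. The number $N$ depends on $M$ and $\epsilon$, but not on $K$ or $L$.

Since $\sigma_L\le\lambda/K$, the probability that $|X|>\lambda/2$ at one of these points is at most $4N/K^2$. This is at most $p/3$ for large $K$. ∎

### C. A bound for all segments at once

For a given $L$, write $h(\ell)=(\ell/L)^{a/2}$.

**Lemma 2.** *There are random variables $A_L\ge1$, with $\mathbb EA_L^2\le C$, such that for all $M\ge2$, all $0\le s<t\le L$ and all $w$,*

$$|X_{s,t}(w)|\le h(t-s)\Big[A_L\phi(L)\ln M+\frac{|w|^2}{M^2L}\Big].\tag{14}$$

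*Each $V_u$ with $0<u<L$ obeys the same bound with prefactor $h(1)$.*

*Proof.* By rounding up, we may take $M$ to be a power of two. For each power of two $n\le L$, put $\kappa_n=c_1h(n)/(M^2L)$, with $c_1$ small. Consider the brackets $[\cdot]_{\kappa_n}$ of the dyadic intervals $[in,(i+1)n]\subset[0,L]$ and of the potentials.

Apply Lemma 1, Eqs. (7) and (8), and a union bound over positions, $n$ and $M$. With probability at least $1-Ce^{-v}$, all these brackets are at most

$$C\phi(n)\big(v+\ln(ML/n)\big)+C\big(v+\ln(ML)\big)\le C(1+v)\,h(n)\phi(L)\ln M .$$

Here we used $\phi(n)\le h(n)^2\phi(L)$ and $h(n)\phi(L)\ge L^{a/2}$. So the brackets are at most $A'h(n)\phi(L)\ln M$, where $A'$ has an exponential tail uniformly in $L$.

Cut $[s,t]$ into dyadic intervals, at most two of each length. Group each potential in Eq. (5) with the interval on its left. The sum of $h(n)$ over these intervals is at most $Ch(t-s)$. For small $c_1$, Eqs. (5) and (6) give

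$$|X_{s,t}(w)+\delta|\le h(t-s)\big[CA'\phi(L)\ln M+|w|^2/(M^2L)+1\big].$$

Averaging at $w=0$ bounds $\delta$, and Eq. (14) follows. ∎

Let $\mu_{s,t}^w$ be the Gibbs measure of the segment with endpoints $w=(x,y)$. Under it, the law of an interior monomer $x_u$ is the Gaussian law $\gamma$ of $z_u$ reweighted by $e^U$, where

$$U(z)=X_{s,u}(x,z)+V_u(z)+X_{u,t}(z,y).$$

Lemma 2 gives

$$|U(z)|\le\Theta+\frac{6h(t-s)}{M^2L}|z-\bar z_u|^2,\qquad \Theta=h(t-s)\Big[3A_L\phi(L)\ln M+\frac{7|w|^2}{M^2L}\Big].\tag{15}$$

Each coordinate has variance at most $L/4$ under $\gamma$. Hence, for $M\ge5$,

$$\ln\mu_{s,t}^w\big(e^{|x_u-\bar z_u|^2/L}\big)\le2\Theta+C.\tag{16}$$

### D. Growth of the fluctuations

**Lemma 3.** *For integers $k\ge1$ and $1\le\ell\le L$,*

$$\phi(k\ell)\le Ck^{3/4}\phi(\ell),\qquad\sum_{s=1}^L\delta(s,\ell)\le CL\phi(\ell).\tag{17}$$

*Proof.* Let $k\ge2$, $n\le k\ell$ and $F=F_{0,n}(0)$, and let $\mu$ refer to the line of length $n$. Split its potentials into at most $k$ groups $(s,t]$ of size at most $\ell$. Primes denote the result of resampling one group.

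Put $\kappa=1/(k^2\ell)$. By Eq. (5) and Jensen's inequality,

$$F-F'\le\mu\big(X_{s,t}-X'_{s,t}+V_t-V'_t\big)\le A+6\kappa\max_u\mu(|x_u|^2),$$

where $A$ is the sum of the four brackets $[\cdot]_\kappa$. Lemma 1 and Eqs. (4), (7), (8) give $(\mathbb EA^2)^{1/2}\le C\phi(\ell)\ln k$. Eq. (16) gives $\mu(|x_u|^2)\le CnA_n\phi(n)$.

The Efron–Stein inequality [13] bounds $\mathrm{Var}\,F$ by the sum over groups of $\mathbb E(F-F')_+^2$. Thus

$$\Sigma(k\ell)\le C\sqrt k\,\big(\phi(\ell)\ln k+\phi(k\ell)/k\big).$$

We also have $\phi(k\ell)\le k^a\max(\phi(\ell),\Sigma(k\ell))$. Since $a\le1/5$, one large fixed $k$ satisfies $\phi(k\ell)\le k^{3/4}\phi(\ell)$ for all $\ell$. Iteration proves the first bound.

The sequence $m_n$ is superadditive, so $\Delta_n=n\lim_j(m_j/j)-m_n$ is nonnegative. Eq. (9) gives $\delta(n,n)\le C\phi(2n)$. Therefore

$$\Delta_n=\sum_{i\ge0}2^{-i-1}\delta(2^in,2^in)\le C\phi(n).$$

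Summing $\delta(s,\ell)=\Delta_\ell+\Delta_s-\Delta_{s+\ell}$ over $s$ proves the second bound. ∎

## III. Upper bound on the barrier

**Proposition 1.** *For every $\eta>0$ there is $C_\eta$ such that $\mathbb P(B(L)\le C_\eta\phi(L))\ge1-\eta$ for all large $L$.*

In this section, constants may also depend on $\eta$. Write $\phi=\phi(L)$ and $r=\sqrt{L\phi}$, and let $\|\cdot\|_2$ be the norm of $L^2(\mu)$. We work on the event

$$A_L\le C,\qquad |\nabla V_t(z)|^2\le L+|z|^2/L^4\quad\text{for all }0<t<L\text{ and all }z.\tag{18}$$

By Lemma 2 and a union bound over unit cubes, it has probability at least $1-\eta$ for large $L$.

### A. Relaxation of one segment

We combine the bisection idea of [4,5] with a conditional-variance recursion of the Lu–Yau type [16]. For an interval $I$, let $\Pi_I$ be the conditional expectation given the monomers outside the interior of $I$.

**Lemma 4.** *If $M\ge5$ and $g$ vanishes for $\|x\|>3Mr$, then*

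$$\|g-\Pi_Ig\|_2^2\le e^{Ch(|I|)\phi\ln M}\,\mathcal E(g).\tag{19}$$

*Proof.* Fix $I=[s,t]$, of length $\ell\ge2$, and its endpoints $w$. All averages below are taken under $\mu_{s,t}^w$ and written $\langle\cdot\rangle$. Let $u=s+\lfloor\ell/2\rfloor$ and $G(z)=\langle g\,|\,x_u=z\rangle$. Then

$$\mathrm{Var}\,g=\langle\mathrm{Var}(g|x_u)\rangle+\mathrm{Var}\,G .$$

Put $\kappa=6h(\ell)/(M^2L)$. After normalization, $\gamma\,e^{\kappa|z-\bar z_u|^2}$ is a Gaussian law of variance at most $L$, so its Poincaré constant is at most $L$. We compare it with the law of $x_u$ in both directions, using Eq. (15). This gives

$$\mathrm{Var}\,G\le L\,\big\langle|\nabla G|^2e^{2\Theta+2\kappa|x_u-\bar z_u|^2}\big\rangle .$$

Differentiating the conditional density gives

$$\nabla G=\langle\nabla_ug\,|\,x_u\rangle+\mathrm{Cov}(g,\,x_{u-1}+x_{u+1}\,|\,x_u).$$

Bound the covariance by the Cauchy–Schwarz inequality, and the variances of $x_{u\pm1}$ by Eq. (16) applied to the two halves. We obtain

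$$\mathrm{Var}\,g\le CL^2\Big\langle e^{Ch(\ell)[\phi\ln M+(|w|^2+|x_u|^2)/(M^2L)]}\big(|\nabla_ug|^2+\mathrm{Var}(g|x_u)\big)\Big\rangle .$$

Given $x_u$, the two halves are independent. So $\mathrm{Var}(g|x_u)$ is at most the sum of the mean variances within each half, and we repeat the argument in each.

The gradient in a given monomer receives one factor per level of bisection. There are $O(\ln L)$ levels, and $h$ decreases geometrically along them. Since $\ln^2L\le Ch(\ell)\phi$, we find

$$\mathrm{Var}\,g\le\big\langle|\nabla g|^2e^{Ch(\ell)[\phi\ln M+\|x\|^2/(M^2L)]}\big\rangle .$$

On the support of $g$ we have $\|x\|^2/(M^2L)\le9\phi$. Averaging over the remaining monomers proves Eq. (19). ∎

### B. Return of distant configurations

Applied to the whole line with $M$ a power of $L$, Lemma 4 would lose a factor $\ln L$. We avoid this loss by showing that a distant line returns through the relaxation of short segments only.

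**Lemma 5.** *There is $M_0$ such that, if $M_0\le M\le L^8$ and $g$ vanishes for $\|x\|>3Mr$, then*

$$\mu(g^2;\|x\|>Mr)\le e^{C\phi M^{-a/16}\ln M}\,\mathcal E(g)+e^{-M\phi}\mu(g^2).\tag{20}$$

*Proof.* Put $k=\lfloor M^{1/8}\rfloor$ and $t_j=\lfloor jL/k\rfloor$. The gaps between these knots lie in $[L/(2k),2L/k]$. A sweep visits the intervals $I_j=[t_{j-1},t_{j+1}]$ for $j=1,\dots,k-1$.

Suppose first that each visit replaces the line on $I_j$ by its chord. This map is linear and does not increase $\|x\|$. Let $\pi(t)=L^2+t(L-t)$. If $|x_{t_i}|\le\alpha\pi(t_i)$ at all knots, then after the visit

$$|x_{t_j}|\le\alpha\Big(\pi(t_j)-\frac{L^2}{4k^2}\Big)\le\alpha\Big(1-\frac1{5k^2}\Big)\pi(t_j).$$

After one sweep the line is straight between knots. Hence $20k^2$ sweeps divide $\|x\|$ by at least $6$. They consist of $n\le20k^3$ visits.

Now let each visit resample the segment from its Gibbs measure, and let $P$ be the Markov operator of these $n$ visits. Each visit produces the chord plus an error. Start from $\|x\|\le3Mr$. As long as all errors are at most $Mr/(2n)$, the line stays within $4Mr$, and it ends within $Mr$. By Eq. (16), the probability of a larger error is at most

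$$nL\exp\Big(C\phi\ln M-\frac{M^2\phi}{4n^2}\Big)\le\tfrac12e^{-M\phi}$$

for large $M_0$, because $n^2\le400M^{3/4}$.

Let $\mathcal D=\{\|x\|>Mr\}$. The adjoint $P^*$ is also a Markov operator, so

$$\mu\big(1_{\mathcal D}(P^*g)^2\big)\le\mu\big(g^2\,P1_{\mathcal D}\big)\le\tfrac12e^{-M\phi}\mu(g^2).$$

Moreover $P^*$ is a product of $n$ of the orthogonal projections $\Pi_{I_j}$. Hence

$$\|g-P^*g\|_2\le n\max_j\|g-\Pi_{I_j}g\|_2 .$$

Apply Lemma 4, with $h(|I_j|)\le CM^{-a/16}$. The factor $2n^2$ is absorbed in the exponential, since $\phi M^{-a/16}\ge1$. ∎

At still larger distances the elastic force suffices. Let $|x|$ be the Euclidean norm of the whole configuration. We have $\sum_t|x_t-x_{t-1}|^2\ge4|x|^2/L^2$, so Eq. (18) gives

$$x\cdot\nabla H\ge2|x|^2/L^2-L^4 .$$

With $\hat x=x/|x|$, it follows that $\hat x\cdot\nabla H-\mathrm{div}\,\hat x\ge4$ for $|x|\ge L^4$ and large $L$. For $g$ supported in this region, integration by parts gives $4\mu(g^2)\le2\mu(g\,\hat x\cdot\nabla g)$. Hence $2\|g\|_2\le\mathcal E(g)^{1/2}$.

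Take $g=\chi f$, with $\chi=\min\{1,e^{-L}(e^{(|x|-L^4)_+}-1)\}$. Since $|\nabla\chi|\le\chi+e^{-L}$, we get $\|\chi f\|_2\le\mathcal E(f)^{1/2}+e^{-L}\|f\|_2$. Therefore

$$\mu(f^2;\|x\|>2L^4)\le2\mathcal E(f)+2e^{-2L}\mu(f^2).\tag{21}$$

### C. Proof of Proposition 1

Let $\mu(f)=0$ and $\mu(f^2)=1$, and put $T(M)=\mu(f^2;\|x\|>Mr)$. Let $g$ be $f$ times a $1$-Lipschitz cutoff, equal to $1$ for $\|x\|\le2Mr$ and to $0$ for $\|x\|\ge3Mr$. Then $\mathcal E(g)\le2\mathcal E(f)+2T(2M)$. For $M_0\le M\le L^8$, Lemma 5 gives

$$T(M)\le e^{C\phi M^{-a/16}\ln M}\big(\mathcal E(f)+T(2M)\big)+e^{-M\phi}.$$

Iterate along $M,2M,4M,\dots$ until $L^8$ is passed, and finish with Eq. (21). There are $O(\ln L)$ steps, and the sum of $M^{-a/16}\ln M$ along the sequence is bounded. So, with $C$ independent of $M\ge M_0$,

$$T(M)\le e^{C\phi}\big(\mathcal E(f)+e^{-M\phi}+e^{-2L}\big).$$

Lemma 4 for $I=[0,L]$ now gives

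$$1\le2\,\mathrm{Var}_\mu g+2T(2M)\le e^{C'\phi\ln M}\big(\mathcal E(f)+e^{-M\phi}+e^{-2L}\big).$$

Fix $M\ge M_0$ with $M>C'\ln M+2$. By Lemma 3, $\phi=o(L)$. Hence $\mathcal E(f)\ge\frac12e^{-C'\phi\ln M}$ for large $L$. ∎

## IV. Lower bound on the barrier

Call $\ell$ a *record length* if $\phi(\ell)=1+\sigma_\ell$.

**Proposition 2.** *For every $\eta\in(0,1)$ there are $k,\ell_0$ such that, for every record length $\ell\ge\ell_0$ and every $L\ge k\ell$,*

$$\mathbb P\big(B(L)\ge\phi(\ell)\big)\ge1-\eta .$$

In this section $\lambda=\phi(\ell)$ and $r=\sqrt{\ell\lambda}$. We look for a tube of length $\ell$ that is much more favorable than its surroundings. A line must give up this advantage to leave the tube, whichever direction it takes.

### A. Deep tubes occur with positive probability

For a constant $D$, define

$$J=\ln E_b\Big[\exp\sum_{0<u<\ell}V_u(b_u)\,;\ \|b\|\le Dr\Big].$$

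**Lemma 6.** *One can fix $D$ so that, for every $K'$, the probability $\mathbb P(J>m_\ell+K'\lambda)$ is bounded away from zero over all large record lengths.*

*Proof.* The variable $X=X_{0,\ell}(0)$ is centered. At a large record length, $\mathbb EX^2\ge\lambda^2/4$. Lemma 1 gives $\mathbb EX^4\le C\lambda^4$. By Hölder's inequality, $\mathbb EX_+=\mathbb EX_-\ge c\lambda$. The Paley–Zygmund inequality then gives $\mathbb P(\pm X\ge2c_2\lambda)\ge2c_2$ for some $c_2>0$.

By Eq. (16) for the line of length $\ell$, its Gibbs probability of leaving the tube is at most $\ell\exp(CA_\ell\lambda-D^2\lambda)$. Fix $D$ so that this is at most $1/2$ with probability at least $1-c_2$. On that event $J\ge m_\ell+X-\ln2$, while $J\le m_\ell+X$ always. Thus

$$\mathbb P(J\le m_\ell)\ge c_2,\qquad\mathbb P(J\le m_\ell+c_2\lambda)\le1-c_2.\tag{22}$$

Let $\Phi$ be the standard normal distribution function. Ehrhard's inequality [17] states that, for a Gaussian measure $\mathbb P$, the function $\Phi^{-1}(\mathbb P(\cdot))$ is concave under Minkowski combinations of convex sets. Since $J$ is a continuous convex function of the potentials, the function

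$$v\mapsto\Phi^{-1}\big(\mathbb P(J\le m_\ell+v\lambda)\big)$$

is concave. This use of the inequality follows Paouris and Valettas [18]. By Eq. (22), the function is bounded below at $v=0$ and above at $v=c_2$. It is therefore bounded above at $v=K'$, uniformly in $\ell$. ∎

### B. Influence of the rest of the line

Put $\kappa=1/(100\ell)$ and $n_0=4/\kappa$, and assume $L\ge4n_0$. By Lemma 3 and $\delta\ge0$, there is a deterministic $s\in[L/4,L/2]$ such that, with $t=s+\ell$,

$$\delta(s,n_0)+\delta(L-t,n_0)\le C\lambda.\tag{23}$$

Integrating out the monomers outside $[s,t]$ produces the boundary weights $e^{G^-(x_s)}$ and $e^{G^+(x_t)}$, where

$$G^-(x)=F_{0,s}(0,x)+V_s(x)-\frac{|x|^2}{2s},\qquad G^+(y)=F_{t,L}(y,0)+V_t(y)-\frac{|y|^2}{2(L-t)}.$$

Write $\bar G^\pm(q)$ for their averages over the unit cube centered at $q$.

**Lemma 7.** *Let $|q|\le Lr/(4\ell)$ and $Q\ge1$. With probability at least $1-C/Q$,*

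$$G^\pm(q+z)\le\bar G^\pm(q)+Q\lambda+\kappa|z|^2\quad\text{for all }z.\tag{24}$$

*Proof.* By reflection it suffices to treat $G^-$. Let $z^*$ maximize $X_{0,s}(0,z)-|z|^2/n_0$. It depends only on $V_1,\dots,V_{s-1}$.

Write Eq. (5) for $X_{0,s+n_0}(0)$, cut at $s$. The variance of $z_s$ lies in $[n_0/2,n_0]$. Restrict $z_s$ to the unit cube centered at $z^*$ and apply Jensen's inequality.

The function $X_{0,s}(0,z)+|z|^2/2$ is convex, being a log-Laplace transform plus a convex quadratic. So the cube average of $X_{0,s}(0,\cdot)$ is at least its central value minus $C$. The other two fields are centered and independent of $z^*$. Averaging over the disorder gives

$$\mathbb E\sup_z\big[X_{0,s}(0,z)-\kappa|z|^2/4\big]\le\delta(s,n_0)+C\ln\ell\le C\lambda .$$

The field $W=X_{0,s}(0,\cdot)+V_s$ is centered and stationary. With Eq. (8), it follows that

$$\sup_z\big[W(q+z)-\bar W(q)-\kappa|z|^2/2\big]$$

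has mean at most $C\lambda$. This variable is at least $-d$, so Markov's inequality applies. Finally, the quadratic term of $G^-$ contributes at most $r|z|/\ell+d\le\kappa|z|^2/2+C\lambda$. ∎

### C. Proof of Proposition 2

Let $\Gamma_n$ be the centered Gaussian density of variance $n$ on $\mathbb R^d$. For a set $\mathcal A$ of configurations on $[s,t]$, the probability $\mu(\mathcal A)$ is proportional to

$$\Omega(\mathcal A)=\int dx\,dy\;e^{G^-(x)+G^+(y)}\,\Gamma_\ell(y-x)\,E_b\Big[e^{\sum_{s<u<t}V_u(z_u)};\mathcal A\Big].$$

Put $R=Dr+\rho$ and $\mathrm{dist}_q=\min_{s<u<t}|x_u-q|$. Define the tube at $q$ and its rim by

$$\mathcal T_q=\Big\{\max_{s<u<t}|x_u-q|\le Dr\Big\},\qquad\partial_q=\{R\le\mathrm{dist}_q\le R+1\}.$$

Let $J_q$ be the copy of $J$ attached to this tube.

*Weight of the tube.* The function

$$\ln\Big(\Gamma_\ell(y-x)\,E_b\big[e^{\sum V_u(z_u)};\mathcal T_q\big]\Big)+\tfrac12(|x|^2+|y|^2)$$

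is a log-Laplace transform, hence convex. Restrict $x$ and $y$ to the unit cube at $q$. Jensen's inequality gives

$$\ln\Omega(\mathcal T_q)\ge\bar G^-(q)+\bar G^+(q)+J_q-C\ln\ell.\tag{25}$$

*Weight of the rim.* Let $N_q$ be the integral $\Omega(\partial_q)$ with both $G^\pm$ replaced by $\kappa|\cdot-q|^2$. To bound it, translate $q$ to the origin. A configuration in the rim has a monomer within $R+1$ of the origin, so

$$N_q\le\sum_{s<u<t}\int_{|z|\le R+1}\!dz\int dx\,dy\;\Gamma_{u-s}(z-x)\,\Gamma_{t-u}(y-z)\,e^{\kappa|w|^2+F_{s,u}(x,z)+V_u(z)+F_{u,t}(z,y)} .$$

Apply Lemma 2 to the segment $[s,t]$, with $M=10$, and use $m_{u-s}+m_{t-u}\le m_\ell$. The exponent is at most $m_\ell+CA_\ell\lambda+2\kappa|w|^2+3\kappa|z|^2$. The Gaussian integrals then give $\ln N_q\le m_\ell+CA_\ell\lambda$.

Call $q$ *clear* if Eq. (24) holds and $\ln N_q\le m_\ell+Q\lambda$. Fix $Q$ so that each $q$ with $|q|\le Lr/(4\ell)$ is clear with probability at least $1-\eta/8$. At a clear point,

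$$\ln\Omega(\partial_q)\le\bar G^-(q)+\bar G^+(q)+m_\ell+3Q\lambda.\tag{26}$$

Call $q$ *deep* if $J_q>m_\ell+K'\lambda$. By Eqs. (25) and (26), we can fix $K'$ so that every point that is both clear and deep satisfies

$$\mu(\mathcal T_q)\ge2e^\lambda\mu(\partial_q).\tag{27}$$

By Lemma 6, the probability $p$ of being deep is at least some $p_0>0$ independent of $\ell$.

*Existence of two traps.* The variable $J_q$ uses only the potentials $V_u$, $s<u<t$, within distance $Dr$ of $q$. The variable $N_q$ uses them only at distances at least $Dr+\rho$, and $G^\pm$ do not use them at all. So being deep and being clear are independent.

Place $n=\lceil8/(\eta p_0)\rceil$ points on a line through the origin, with spacing $3(R+1)$. For large $k$ they all satisfy $|q|\le Lr/(4\ell)$. Their variables $J_q$ are independent.

By Chebyshev's inequality, at least $np/2$ of them are deep, except with probability $4/(np)\le\eta/2$. By Markov's inequality, at most $np/4$ are deep but not clear, except with probability $\eta/2$. Since $np/4\ge2$, two of the points satisfy Eq. (27) with probability at least $1-\eta$.

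*Test function.* Name these points $q,q'$ so that $\mu(\mathcal T_q)\le\mu(\mathcal T_{q'})$, and take

$$f=\min\{1,(\mathrm{dist}_q-R)_+\}.$$

This function equals $0$ on $\mathcal T_q$ and $1$ on $\mathcal T_{q'}$, so $\mathrm{Var}_\mu f\ge\mu(\mathcal T_q)/2$. Also $\mathcal E(f)\le\mu(\partial_q)$. Eqs. (2) and (27) give $\tau_L\ge e^\lambda$. ∎

### D. Proof of the Theorem

Fix $\eta$ and take $k$ from Proposition 2. Let $L_1=\lfloor L/k\rfloor$, and let $\ell$ attain the maximum that defines $\phi(L_1)$. Then $\ell$ is a record length, and Lemma 3 gives

$$\phi(\ell)=(\ell/L_1)^a\phi(L_1)\ge c_\eta(\ell/L)^a\phi(L).$$

If $\ell\ge\ell_0$ we use Proposition 2. Otherwise $\phi(\ell)$ is bounded and we use $B(L)\ge1$. Together with Proposition 1, this shows that for large $L$, with probability at least $1-2\eta$,

$$c_\eta(\ell/L)^a\phi(L)\le B(L)\le C_\eta\phi(L).\tag{28}$$

For (i), choose $a<\epsilon$, use Eq. (4), and let $\eta$ tend to zero.

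For (ii), choose $a<a_0$. The hypothesis gives $\phi\le C\Sigma$. It also gives

$$\Sigma(L_1)\le\phi(L_1)\le(L_1/\ell)^a\Sigma(\ell)\le C(\ell/L_1)^{a_0-a}\Sigma(L_1).$$

Hence $\ell\ge cL_1$, and Eq. (28) proves the claim. ∎

## V. Consequences for the non-equilibrium dynamics

### A. Discussion of the conjecture ψ = d_s/2

The conjecture of [2] assumes that $\theta$ exists and that $\zeta=1/2-\theta$ is positive. Under these same assumptions, the Theorem gives

$$\psi=\theta=\frac{d_s}{2}-\zeta<\frac{d_s}{2}\tag{29}$$

in every dimension.

The proof of Lemma 4 shows why local moves can respect the cancellation between energy and entropy. The monomers on either side of a midpoint are integrated out, so moving the midpoint involves only free energies. The cost of equilibrating the two halves is then paid once per scale, and these costs form a geometric series.

### B. Comparison with available numerical results

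We do not prove that $\theta$ exists, nor compute it. With the accepted values quoted in [2], Eq. (29) gives $\psi=1/3$ for $d=1$, $\psi\simeq0.244$ for $d=2$, and $\psi\simeq0.186$ in the low-temperature phase for $d=3$. The first value agrees with the simulations of Noh and Park [8].

Kolton, Rosso and Giamarchi [6] measured $\psi\simeq0.49$ for $d=1$, and attributed the excess over $1/3$ to a logarithmic factor. When $\sigma_L$ is of order $L^{1/3}$, part (ii) excludes both this factor and the exponent $1/2$ for the relaxation time.

Their measurement concerns the length that grows after a quench from a flat line. Identifying it with the inverse function of $\tau_L$ is the usual scaling assumption, which we have not proved. Under that assumption, $0.49$ is a finite-size effective exponent.

## VI. Conclusion

For an elastic line in a finite-range Gaussian potential, we have proved that the barrier exponent equals the free-energy exponent, in every dimension and at every positive temperature. When the fluctuations grow as a power, the barrier has the same order of magnitude, so the logarithm in the estimates of [4,5] is absent for the relaxation time.

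The proof uses the fact that fixing one monomer splits a line into two independent parts. It therefore does not address the conjecture of [2] for higher-dimensional interfaces or for spin glasses.

## References

[1] D. A. Huse and C. L. Henley, Phys. Rev. Lett. 54, 2708 (1985).

[2] C. Monthus and T. Garel, arXiv:0712.3358.

[3] D. S. Fisher and D. A. Huse, Phys. Rev. B 43, 10728 (1991).

[4] L. V. Mikheev, B. Drossel and M. Kardar, Phys. Rev. Lett. 75, 1170 (1995); B. Drossel and M. Kardar, arXiv:cond-mat/9508024.

[5] B. Drossel, arXiv:cond-mat/9506020.

[6] A. B. Kolton, A. Rosso and T. Giamarchi, Phys. Rev. Lett. 95, 180604 (2005).

[7] J. L. Iguain, S. Bustingorry, A. B. Kolton and L. F. Cugliandolo, arXiv:0903.4878.

[8] J. D. Noh and H. Park, Phys. Rev. E 80, 040102(R) (2009).

[9] Y. Bakhtin and H.-B. Chen, arXiv:2101.05653.

[10] P. Caputo and J. Sohier, arXiv:1504.02354.

[11] S. Ganguly and R. Gheissari, arXiv:2611.31180.

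[12] U. Schulz, J. Villain, E. Brézin and H. Orland, J. Stat. Phys. 51, 1 (1988).

[13] S. Boucheron, G. Lugosi and P. Massart, *Concentration Inequalities* (Oxford University Press, 2013).

[14] R. Basu, V. Sidoravicius and A. Sly, arXiv:2312.14143.

[15] S. Armstrong and A. Bou-Rabee, arXiv:2610.42124.

[16] S. L. Lu and H.-T. Yau, Commun. Math. Phys. 156, 399 (1993).

[17] A. Ehrhard, Math. Scand. 53, 281 (1983); V. I. Bogachev, *Gaussian Measures* (AMS, 1998), Section 4.2.

[18] G. Paouris and P. Valettas, Ann. Probab. 46, 1441 (2018); P. Valettas, J. Anal. Math. 139, 341 (2019).
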